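\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{definition*}{Definition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{\bf Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

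\title[Inverse resonance problem for expanding maps]
{Inverse resonance problem for expanding maps of the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Ruelle resonances, inverse problems, expanding maps, transfer operators, trace formula}

\begin{abstract}
We consider smooth expanding maps of the circle and their Ruelle resonances.
We solve the characterization problem in every degree $d\ge2$: a finite or infinite
sequence in the punctured unit disc consists of all resonances of some $C^\infty$
expanding map, counted with multiplicity, if and only if it is invariant under complex
conjugation and can accumulate only at zero. In addition, we show that

1) the small resonances of any map can be replaced by arbitrary ones by a small
perturbation, which leaves the other resonances in place,

2) maps with finitely many resonances are dense in the $C^\infty$ topology,

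3) the counting function of a generic map obeys no prescribed upper or lower growth bound,

4) the trace formula known for analytic maps fails for smooth maps.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
We study an inverse problem for expanding maps of the circle $\T=\R/\Z$. These maps are
the basic model of chaotic dynamics, and their resonances are the rates at which
correlations decay (see e.g. \cite{B00}). Fix an integer $d\ge2$.

\begin{definition*}
$\cE_d$ is the set of all $C^\infty$ maps $T:\T\to\T$ of degree $d$ such that $T'>1$.
It carries the $C^\infty$ topology.
\end{definition*}

The transfer operator $L=L_T$ of a map $T\in\cE_d$ is given by
\begin{equation}\label{L}
    (Lf)(x)=\sum_{Ty=x}\frac{f(y)}{T'(y)},\qquad x\in\T.
\end{equation}
It satisfies $\int (g\circ T)f\,dx=\int g\,Lf\,dx$. In particular, it acts on the space
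$X^\infty$ of smooth complex functions with zero mean. The nonzero eigenvalues of $L$ on
$X^\infty$ are called \textit{(Ruelle) resonances}. The multiplicity of a resonance $\la$
is the dimension of its root space $\bigcup_{m\ge1}\ker(L-\la)^m$. We write $\Res T$ for
the multiset of all resonances. The trivial eigenvalue $1$, which comes from the invariant
density, is not included. If $T$ preserves the Lebesgue measure, then for all smooth $f,g$
and every $r>0$ one has
$$
    \int (g\circ T^n)f\,dx=\int f\,dx\int g\,dx
    +\sum_{\la\in\Res T,\ |\la|\ge r}c_\la(n)\la^n+O(r^n),\qquad n\to\infty,
$$
with polynomials $c_\la$ depending on $f,g$.

By the results of Ruelle \cite{R89}, the resonances lie in the open unit disc, have finite
multiplicities and can accumulate only at zero. They are symmetric with respect to the real
line, since $L$ is real. We answer the following questions.
\begin{enumerate}[(i)]
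    \item \textit{Characterization.} Are there any other restrictions on $\Res T$?
    \item \textit{Uniqueness.} Is a map determined by $\Res T$ up to smooth conjugacy?
    \item \textit{Variation.} Can some resonances be changed while all others stay fixed?
\end{enumerate}

Even single resonances are not easy to produce. The linear map $x\mapsto dx$ has none.
Keller and Rugh \cite{KR04} gave an example of an analytic map with a resonance.
Slipantschuk, Bandtlow and Just \cite{SBJ13,BJS17} computed the resonances of expanding
Blaschke products. They are the numbers $\mu^n,\overline\mu^{\,n}$, $n\ge1$, where $\mu$ is
the multiplier at the fixed point inside the disc. Thus one resonance can be prescribed, but
in this family it determines all the others. Bandtlow and Naud \cite{BN19} obtained lower
bounds on the resonances for a dense set of analytic maps, see also \cite{N12}. Regions free
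of resonances for special classes of maps were found in \cite{BKL22}. For related examples of
Anosov diffeomorphisms we refer to \cite{A17,PS23}.

The resonances of an analytic map decay exponentially and satisfy a trace formula
\cite{R76}. Upper bounds in Denjoy--Carleman classes were proved by J\'ez\'equel \cite{J21}.
The work closest to ours is another paper of J\'ez\'equel \cite{J20}. He constructed smooth
weights over a horseshoe for which the weighted transfer operator has arbitrarily many
resonances, or violates trace formulas. There the dynamics is fixed and the weight is free.
In (\ref{L}) the weight is dictated by the map.

For other operators, more is known about prescribing spectra. Colin de Verdi\`ere \cite{C87}
prescribed a finite part of the spectrum of a Laplacian. Korotyaev \cite{K04} characterized the
resonances of Schr\"odinger operators on the half-line in terms of Jost functions, and showed
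that finitely many of them can be moved. To our knowledge, no characterization was known for
expanding maps. Nor are we aware of an earlier map in $\cE_d$ with a finite nonempty set of
resonances.

The main difficulty is to remove resonances, not to create them. The perturbations we use
have infinite rank, and they produce new resonances of their own. We proceed as follows.
\begin{enumerate}[(i)]
    \item We change the map on small intervals whose orbits stay for a long time near a fixed
    point. The spectral problem then reduces exactly to a polynomial operator pencil.
    \item By the inverse function theorem, we prescribe this pencil exactly on a
    finite-dimensional invariant space. Hence the pencil is triangular.
    \item On the quotient space the perturbation gains a factor given by the multiplier of the
    fixed point. So the uncontrolled resonances are smaller by a fixed factor, and
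    iteration pushes them to zero.
\end{enumerate}
Perturbations accumulating along orbits that approach a fixed point were used for weights in
\cite{J20}. The reduction in (i) is of the same kind as operator renewal equations
\cite{S02}, and (ii) is a version of pole assignment from control theory \cite{W67}.

\subsection{Main results}
For a multiset $\sigma\subset\C$ and $r>0$, let $\sigma_{\ge r}$ be its part in
$\{|\la|\ge r\}$. The necessary conditions listed above define the following class.

\begin{definition*}
$\cR$ is the set of all multisets $\sigma\subset\{0<|\la|<1\}$ such that $\sigma_{\ge r}$ is
finite for every $r>0$, and $\la$ and $\overline\la$ always have the same multiplicity in
$\sigma$. Finite and empty multisets are allowed.
\end{definition*}

Our first theorem says that these conditions are also sufficient.

\begin{theorem}\label{t1}
Let $d\ge2$.
\begin{enumerate}[i)]
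    \item The mapping $T\mapsto\Res T$ from $\cE_d$ to $\cR$ is surjective.
    \item For every $\sigma\in\cR$ there is a continuum of maps $T\in\cE_d$ with
    $\Res T=\sigma$ which preserve the Lebesgue measure and are pairwise not $C^1$ conjugate.
\end{enumerate}
\end{theorem}

\begin{remark}
1) The theorem prescribes the whole spectrum. For example, for each real $\la$ with
$0<|\la|<1$ there is a map of degree $2$ whose only resonance is the simple resonance $\la$.
Its correlations equal $c\la^n$ up to a superexponentially small error.

2) The theorem is false for analytic maps, whose resonances decay exponentially.
\end{remark}

We derive Theorem \ref{t1} from a local result. It shows that near any map all small
resonances are free parameters, simultaneously. Note that every $T\in\cE_d$ has exactly $d-1$
fixed points. For two maps of the same degree, $S-T$ denotes the difference of suitable lifts,
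which is a periodic function.

\begin{theorem}\label{t2}
Let $T\in\cE_d$, let $p$ be a fixed point of $T$ and let $\La=T'(p)$. Let $k\ge1$ be an integer
and let $0<\rho\le\La^{-k}$. Suppose that $\sigma\in\cR$ satisfies
$$
    \sigma_{\ge\rho}=(\Res T)_{\ge\rho}.
$$
Then for every $\ve>0$ there exists $S\in\cE_d$ such that
$$
    \Res S=\sigma,\qquad \|S-T\|_{C^k}<\ve,\qquad S(p)=p,\qquad S'(p)=\La.
$$
\end{theorem}

\begin{remark}
1) The admissible radius $\rho$ has to tend to zero as $k\to\infty$, because resonances are
continuous in the $C^\infty$ topology (Lemma \ref{l2}). We do not claim that the bound
$\La^{-k}$ is optimal.

2) The proof uses the smoothness of the root functions. It does not apply to Anosov
diffeomorphisms, whose resonant states are distributions.
\end{remark}

\subsection{Counting function and trace formula}
We give two applications. The first one concerns the counting function
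$\cN(r,T)=\#(\Res T)_{\ge r}$, where multiplicities are taken into account.

\begin{corollary}\label{c1}
\begin{enumerate}[i)]
    \item The maps with finitely many resonances are dense in $\cE_d$.
    \item Let $g,h:(0,1)\to(0,\infty)$ be arbitrary functions with $h(r)\to\infty$ as $r\to0$.
    Then all $T$ in a dense $G_\delta$ subset of $\cE_d$ satisfy
    $$
        \limsup_{r\to0}\frac{\cN(r,T)}{g(r)}=\infty,\qquad
        \liminf_{r\to0}\frac{\cN(r,T)}{h(r)}=0.
    $$
\end{enumerate}
\end{corollary}

The second one concerns the trace formula
\begin{equation}\label{tr}
    \sum_{T^nx=x}\frac1{(T^n)'(x)-1}=1+\sum_{\la\in\Res T}\la^n,\qquad n\ge1,
\end{equation}
which holds for analytic $T\in\cE_d$ by \cite{R76}.

\begin{corollary}\label{c2}
\begin{enumerate}[i)]
    \item There is $T\in\cE_d$ for which the series in (\ref{tr}) diverges for every $n\ge1$.
    \item For every $n_0\ge1$ there is $T\in\cE_d$ without resonances for which (\ref{tr}) fails
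    for all $n\le n_0$.
\end{enumerate}
\end{corollary}

\begin{remark}
So the failure of trace formulas, found in \cite{J20} for specially chosen weights, occurs
already for the operator (\ref{L}).
\end{remark}

\section{Preliminary}

\subsection{Notations}
For an integer $s\ge0$ we set
$$
    X^s=\Big\{f\in C^s(\T,\C)\ \Big|\ \int f\,dx=0\Big\},\qquad
    \|f\|_{C^s}=\sum_{i=0}^s\sup|f^{(i)}|.
$$
A real space or operator and its complexification are denoted by the same letter. For a power
series $a(\zeta)=\sum a_j\zeta^j$ and $t>0$ we put $|a|_t=\sum|a_j|t^j$. This norm is
submultiplicative.

We recall the multiplicity of Gohberg and Sigal \cite{GS71}. Let $F(z)$ be a holomorphic family
of Fredholm operators on a Banach space, defined near $z_0$ and invertible for $z\ne z_0$. Put
$$
    m(z_0,F)=\frac1{2\pi i}\Tr\oint F'(z)F(z)^{-1}dz,
$$
where the integral is taken over a small circle around $z_0$. This number does not change if $F$
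is multiplied on either side by a holomorphic invertible family. If $F=F_1\oplus I$ with $F_1$
acting in a finite-dimensional space, then it is the order of the zero of $\det F_1$ at $z_0$.
If $F(z)=I-zL$ and $z_0\neq 0$, then it is the algebraic multiplicity of $1/z_0$ as an eigenvalue
of $L$.

\subsection{Transfer operators}
Let $T\in\cE_d$ and let $T'\ge1/\theta$, where $\theta<1$. We fix $s\ge1$ such that
$\alpha=d\theta^{s+1}<1$. Locally $Lf=\sum(f\circ h)h'$, where $h$ runs over the $d$ inverse
branches of $T$, and $0<h'\le\theta$. Differentiation gives
\begin{equation}\label{LY}
    \|Lf\|_{C^s}\le\alpha\|f\|_{C^s}+C\|f\|_{C^{s-1}},\qquad
    \|Lf\|_{C^{s-1}}\le C\|f\|_{C^{s-1}},
\end{equation}
where $C\ge1$ depends only on $s$, $d$ and a bound for $\|T'\|_{C^s}$. By Hennion's theorem
\cite{H93}, the essential spectral radius of $L$ on $X^s$ is at most $\alpha$. The following facts
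are classical, see \cite{R89} and Chapter 2 of \cite{B00}.

\begin{lemma}\label{l1}
The spectrum of $L$ on $X^s$ in $\{|\la|>\alpha\}$ consists of isolated eigenvalues of finite
multiplicity, all of modulus less than $1$. Their root spaces lie in $X^\infty$, so that they are
exactly the resonances in this region, with the same multiplicities. In particular,
$\Res T\in\cR$. Moreover, $T$ preserves a probability measure with a positive $C^\infty$ density.
\end{lemma}

We also use the stability theorem from \cite{KL99} (Theorem 1 and Corollary 1 there), in the
following form.

\begin{theorem*}[Keller--Liverani]
Let $(X,\|\cdot\|)$ be a Banach space whose unit ball is totally bounded in a second norm
$|\cdot|\le\|\cdot\|$. Let $L_\nu$, $1\le\nu\le\infty$, be bounded operators on $X$. Suppose that
for some $0<\alpha<1\le M$ and $C>0$, and for all $\nu,n,f$,
$$
    |L_\nu^nf|\le CM^n|f|,\qquad \|L_\nu^nf\|\le C\alpha^n\|f\|+CM^n|f|,
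$$
and that $\sup_{\|f\|\le1}|L_\nu f-L_\infty f|\to0$ as $\nu\to\infty$. Let $r>\alpha$ and let
$\delta>0$ be small enough. Then for all large $\nu$ the spectrum of $L_\nu$ in $\{|\la|>r\}$ lies
within distance $\delta$ of the spectrum of $L_\infty$. Moreover, for every eigenvalue $\la$ of
$L_\infty$ with $|\la|>r$, the spectral projections of $L_\nu$ and $L_\infty$ for the disc of radius
$\delta$ around $\la$ have equal ranks.
\end{theorem*}

\begin{lemma}\label{l2}
Let $T_\nu\to T$ in $\cE_d$, and let $T$ have no resonances of modulus $r>0$. Then
$\cN(r,T_\nu)=\cN(r,T)$ for large $\nu$. After a suitable enumeration, the elements of
$(\Res T_\nu)_{\ge r}$ converge to those of $(\Res T)_{\ge r}$.
\end{lemma}

\begin{proof}
We take one $\theta<1$ for all the maps and choose $s$ with $\alpha<\min(r,1)$. Then (\ref{LY})
holds with a common constant $C$. Iterating it, we get
$$
    \|L_{T_\nu}^nf\|_{C^s}\le\alpha^n\|f\|_{C^s}+(2C)^n\|f\|_{C^{s-1}},\qquad
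    \|L_{T_\nu}^nf\|_{C^{s-1}}\le C^n\|f\|_{C^{s-1}},
$$
and the same for $T$. The inverse branches of $T_\nu$ converge to those of $T$ with all
derivatives. By the mean value theorem, $L_{T_\nu}-L_T\to0$ in the norm of operators from $X^s$ to
$X^{s-1}$. It remains to apply the Keller--Liverani theorem, with a radius slightly smaller than
$r$, and Lemma \ref{l1}.
\end{proof}

\subsection{Blaschke products}
We need initial maps with a weakly repelling fixed point. Their resonances are known from
\cite{SBJ13,BJS17}. We include a short proof of the bound that we use.

\begin{lemma}\label{l3}
For every $\La\in(1,d)$ there is $T\in\cE_d$ such that $T(0)=0$, $T'(0)=\La$, and all resonances
of $T$ satisfy $|\la|<1/\La$.
\end{lemma}

\begin{proof}
Let $0<t<1$. In the variable $w=e^{2\pi ix}$ we define $T$ by the Blaschke product
$$
    b(w)=w\Big(\frac{w+t}{1+tw}\Big)^{d-1}.
$$
Then $T'(x)=1+(d-1)(1-t^2)|w+t|^{-2}>1$ and $T(0)=0$. We choose $t$ so that
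$T'(0)=1+(d-1)\frac{1-t}{1+t}$ equals $\La$.

For $n\ge1$, the $m$-th Fourier coefficient of $Lw^n$ is $\int w^n\overline{b^m}\,dx$. Since $b$ is
analytic in the disc and $b(w)=t^{d-1}w+O(w^2)$, this coefficient vanishes for $m\le0$ and for $m>n$,
and it equals $t^{(d-1)n}$ for $m=n$. Negative $n$ are treated by complex conjugation. So the spaces
$V_n=\operatorname{span}\{w^m\mid 1\le|m|\le n\}$ are invariant, and the eigenvalues of $L$ on them
are positive powers of $t^{d-1}$.

Let $\la$ be a resonance and let $s$ be large. The union of the spaces $V_n$ is dense in $X^s$.
Hence the spectral projection for $\la$ is nonzero on some $V_n$, and $\la$ is an eigenvalue of
$L|_{V_n}$. Thus $|\la|\le t^{d-1}$. Finally, Bernoulli's inequality gives
$t^{1-d}\ge1+(d-1)\frac{1-t}{t}>\La$.
\end{proof}

\subsection{Primary factors}
The next lemma is a polynomial version of the Weierstrass primary factors. The polynomial $a$ will
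remove a zero, and the polynomial $b$ will help to insert one.

\begin{lemma}\label{l4}
Let $0<t<1$, $r>0$, $\delta>0$ and $n_0\ge1$. There are real polynomials $a,b$ without zeros in
$\{|\zeta|\le1/r\}$ such that both polynomials
$$
    a(\zeta)-(1-\zeta),\qquad (1-\zeta)b(\zeta)-1
$$
are divisible by $\zeta^{n_0}$ and have norm $|\cdot|_t$ less than $\delta$.
\end{lemma}

\begin{proof}
Write $-\log(1-\zeta)=l_n+q_n$, where $l_n=\sum_{1\le j<n}\zeta^j/j$ and
$q_n=\sum_{j\ge n}\zeta^j/j$. Then
$$
    e^{-l_n}-(1-\zeta)=(1-\zeta)(e^{q_n}-1),\qquad (1-\zeta)e^{l_n}-1=e^{-q_n}-1.
$$
Both series are divisible by $\zeta^n$. Since $|q_n|_t\to0$, we can fix $n\ge n_0$ such that their
norms are less than $\delta$. The functions $e^{\mp l_n}$ are entire and have no zeros. We take for
$a$ and $b$ their Taylor polynomials of a sufficiently high degree.
\end{proof}

\subsection{Preimages of a fixed point}
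Let $T\in\cE_d$ and $Tp=p$. We choose the points near which the map will be changed, and construct a
right inverse of a power of $L$ that avoids them.

\begin{lemma}\label{l5}
Let $f_1,\dots,f_m$ be linearly independent real continuous functions on $\T$. There are $N\ge2$ and
a set $E=\{x_1,\dots,x_m\}$ with the following properties.
\begin{enumerate}[i)]
    \item $\det(f_i(x_a))_{i,a=1}^m\ne0$.
    \item $T^NE=\{p\}$, and $T^iE\cap E=\emptyset$ for all $i\ge1$.
    \item For every arc $W$ with nonempty interior there are $M\ge1$, a neighbourhood $\Omega$ of
    $E$, and a real linear operator $R:X^\infty\to X^\infty$ such that for all $f\in X^\infty$
    $$
        \supp Rf\subset\Int W,\qquad L^MRf=f,\qquad
        (L^iRf)|_\Omega=0\quad\text{for }0\le i<M.
    $$
\end{enumerate}
\end{lemma}

\begin{proof}
The tuples $(x_1,\dots,x_m)$ satisfying i) form a nonempty open set. It stays nonempty and open if we
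also require that the points $Tx_a$ be distinct. Fix $p'\ne p$ with $Tp'=p$. The largest gap in the
set $T^{-(N-1)}(p')$ tends to zero as $N\to\infty$. Hence for some $N\ge2$ there is such a tuple with
$T^{N-1}x_a=p'$ for all $a$. Put $O=\bigcup_{i\ge1}T^iE$. Then $T^{N-1}O=\{p\}$, while
$T^{N-1}E=\{p'\}$. This proves i) and ii).

To prove iii), choose $M>N$ such that $T^{l}(\Int W)=\T$ for all $l\ge M-N$. Consider the open set
$$
    V=\{x\in\Int W\mid T^lx\notin E\text{ for }0\le l<M\}.
$$
We claim that $T^MV=\T$. If $y\notin O$, then every $x\in\Int W$ with $T^Mx=y$ belongs to $V$. Let
$y\in O$, so that $y=T^ix_a$ with $1\le i\le N$. Take $x^*\ne x_a$ with $Tx^*=Tx_a$. Then
$x^*\notin E$, since $T$ is injective on $E$, and $x^*\notin O$, since $T^{N-1}x^*=p'$. Choose
$x\in\Int W$ with $T^{M-i}x=x^*$. The points of its orbit before $x^*$ are not in $E$, because
$x^*\notin O$. The points after $x^*$ lie in $O$, so they are not in $E$ either. Thus $x\in V$ and
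$T^Mx=y$.

The map $T^M$ is open and $\T$ is compact. Therefore there is a smooth function $\chi\ge0$ with compact
support in $V$ such that $L^M\chi>0$ everywhere. We put
$$
    Rf=\chi\cdot\Big(\frac f{L^M\chi}\Big)\circ T^M.
$$
Then $L^MRf=f$, and hence $\int Rf\,dx=0$. For $0\le i<M$ the support of $L^iRf$ lies in the compact
set $T^i(\supp\chi)$, which does not meet $E$.
\end{proof}

\section{Proof of the main theorems}

The main step is the following proposition. It states that any matrix polynomial close to
$I-zL|_Y$, in a suitable sense, describes the large resonances of a nearby map. The point is that
$r$ may be smaller than $\rho$. On the circle $|z|=1/r$ the polynomial $P$ can then be very large and
very badly conditioned.

\begin{proposition}\label{p1}
Let $T\in\cE_d$, $Tp=p$, $\La=T'(p)$, $k\ge1$, and
$$
    0<\rho\le\La^{-k},\qquad \rho/\La<r<\rho.
$$
Let $Y\ne\{0\}$ be a finite-dimensional $L$-invariant space of real functions from $X^\infty$, whose
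complexification contains the root spaces of all resonances with $|\la|\ge r$. Put $A=L|_Y$ and fix a
norm on $Y$. Then for every $\ve>0$ there are $\delta>0$ and $n_0\ge2$ with the following property.
For any polynomial
\begin{equation}\label{P}
    P(z)=I-zA-\sum_{j\ge n_0}z^jP_j,\qquad \|P_j\|\le\delta\rho^j,
\end{equation}
whose coefficients are real operators on $Y$, there is $S\in\cE_d$ such that
\begin{enumerate}[i)]
    \item $\|S-T\|_{C^k}<\ve$, and $S=T$ near $p$;
    \item $(\Res S)_{\ge r}$ consists of the reciprocals of the zeros of $\det P$ in
    $\{|z|\le1/r\}$, counted with multiplicity.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1. Objects that do not depend on $P$.}
Fix $\theta<1$ with $\min T'>1/\theta$. Decreasing $\ve$, we may assume that $\|S-T\|_{C^1}<\ve$
implies $S'>1/\theta$. Fix $s\ge1$ such that
\begin{equation}\label{s}
    d\theta^{s+1}<r,\qquad \La^{-s}\le\rho.
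\end{equation}
Let $f_1,\dots,f_m$ be a basis of $Y$, and let $N$ and $E$ be given by Lemma \ref{l5}.

By Sternberg's theorem \cite{S57}, a smooth map of an interval is smoothly linearizable near a
repelling fixed point. So there is a smooth increasing embedding $\kappa:[-1,1]\to\T$ with
$$
    \kappa(0)=p,\qquad T(\kappa(t/\La))=\kappa(t).
$$
Replacing $\kappa(t)$ by $\kappa(ct)$, we can make its image as small as we wish. Let
$\gamma_a:[-1,1]\to\T$ be the embeddings with $T^N\circ\gamma_a=\kappa$ and $\gamma_a(0)=x_a$, and let
$U$ be the union of their images. By Lemma \ref{l5}, ii), we may assume that these images are pairwise
disjoint and that
\begin{equation}\label{sep}
    T^iU\cap U=\emptyset,\qquad 1\le i\le N.
\end{equation}
Note that $T^NU=\kappa([-1,1])$.

Fix a closed interval $J\subset(1/\La,1)$ of positive length. The intervals $\La^{-j}J$, $j\ge0$, are
pairwise disjoint. Let $M,\Omega,R$ be given by Lemma \ref{l5}, iii), for $W=\kappa(J)$. We put
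$$
    Y'=\sum_{i=0}^{M-1}L^iRY,\qquad \cY=Y+Y'.
$$
The finite-dimensional space $\cY$ is $L$-invariant, and $L^M\cY\subset Y$. All functions in $Y'$ vanish
on $\Omega$. By Lemma \ref{l5}, i), the space $X^s$ is the direct sum of $Y$ and
$\{f\in X^s\mid f|_E=0\}$. Let $Z$ be a closed complement of $Y'$ in the second summand. Then
\begin{equation}\label{dec}
    X^s=\cY\oplus Z,\qquad \cY=Y\oplus Y',\qquad f|_E=0\quad\text{for }f\in Z.
\end{equation}
Let $\Pi:\cY\to Y$ be the projection along $Y'$.

We shall take $n_0=n+N+M$ with $n$ large, and $\delta\le1$ small. Put $B_j=P_{j+N+M}$, so that
$$
    P(z)=I-zA-z^MB(z),\qquad B(z)=\sum_jz^{N+j}B_j,\qquad \|B_j\|\le\delta\rho^j.
$$
From now on, $j$ runs over the finite set of indices with $B_j\ne0$. All of them satisfy $j\ge n$. The
constants $C,C_l$ below do not depend on $j$, $n$, $\delta$ or $P$.

\smallskip
\textit{Step 2. Construction of $S$.}
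For a function $f$ on $\T$ we write $f^a=(f\circ\gamma_a)\gamma_a'$. Define
$\Phi:[-1,1]^m\to\R^m$ by
$$
    \Phi_i(t_1,\dots,t_m)=\sum_{a=1}^m\int_0^{t_a}f_i^a(v)\,dv.
$$
We have $\Phi(0)=0$, and the matrix $\Phi'(0)=(f_i(x_a)\gamma_a'(0))$ is invertible. Let $\Psi$ be the
smooth local inverse of $\Phi$, defined near a closed ball centered at $0$. Next, define
$G_j:J\to\R^m$ by
$$
    G_{j,i}(t)=\int_0^t(RB_jf_i)(\kappa(v))\,\kappa'(v)\,dv,\qquad i=1,\dots,m.
$$
The function $RB_jf_i$ has zero mean and is supported in $\Int W$. Hence $G_j$ vanishes near the ends of
$J$. Since $Y$ is finite-dimensional, $\|G_j\|_{C^l}\le C_l\delta\rho^j$ for every $l$.

Let $\mathbf 1=(1,\dots,1)$. For large $n$ and small $\delta$ we can define
\begin{equation}\label{u}
    u_j(t)=\Psi\big(\Phi(\La^{-j}t\mathbf 1)+G_j(t)\big)=\La^{-j}t\mathbf 1+\eta_j(t),\qquad t\in J.
\end{equation}
Here
$$
    \eta_j(t)=\int_0^1\Psi'\big(\Phi(\La^{-j}t\mathbf 1)+vG_j(t)\big)\,G_j(t)\,dv.
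$$
Thus $\eta_j$ vanishes near the ends of $J$, and
\begin{equation}\label{eta}
    \|\eta_j\|_{C^l}\le C_l\delta\rho^j,\qquad l\ge0.
\end{equation}
Since $\rho\le1/\La$, for small $\delta$ every component $u_{j,a}$ of $u_j$ has a positive derivative. So
it is a diffeomorphism of $J$ onto $\La^{-j}J$, equal to $\La^{-j}t$ near the ends. We define a smooth
diffeomorphism $\vp$ of $\T$ by
$$
    \vp(\gamma_a(\La^{-j}t))=\gamma_a(u_{j,a}(t)),\qquad t\in J,
$$
and by $\vp(x)=x$ outside the sets $I_j=\bigcup_a\gamma_a(\La^{-j}J)$. Finally, we put
$S=T\circ\vp^{-1}$.

In the chart $\gamma_a$, on the interval $\La^{-j}J$, the map $\vp$ has the form
$v\mapsto v+\eta_{j,a}(\La^jv)$. By (\ref{eta}), the second term has $C^k$ norm at most
$C\delta(\rho\La^k)^j\le C\delta$. The intervals are disjoint, so $\|\vp-\mathrm{id}\|_{C^k}\le C\delta$,
whatever their number is. Hence $\|S-T\|_{C^k}<\ve$ and $S\in\cE_d$ if $\delta$ is small. By (\ref{sep}),
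$S=T$ on $\kappa([-1,1])$. This proves i).

\smallskip
\textit{Step 3. Reduction to a pencil.}
A change of variables gives $L_S=L(I+D)$, where $Df=(f\circ\vp)\vp'-f$. We write $D=\sum_jD_j$, where $D_jf$
equals $Df$ on $I_j$ and vanishes elsewhere. The map $\vp$ preserves every component of $I_j$ and is the
identity near its ends. Therefore $D_j$ is a bounded operator on $X^s$, and $D_jf=0$ if $f|_{I_j}=0$.

For $1\le i\le N+j$ the set $T^iI_j$ lies in $TU\cup\dots\cup T^NU$. By (\ref{sep}), it does not meet $U$.
Consequently,
\begin{equation}\label{DLD}
    D_{j'}L^iD_j=0\qquad\text{for all }j,j'\text{ and }1\le i\le N+j.
\end{equation}
We introduce the operators $K_j=L^{N+j}D_j$ and the operator polynomials
$$
    K(z)=\sum_jz^{N+j}K_j,\qquad Q(z)=\sum_j\sum_{i=1}^{N+j-1}z^iL^iD_j.
$$
The inner sum telescopes, which gives $(I-zL)Q(z)=zLD-K(z)$. By (\ref{DLD}), we have $DQ(z)=0$ and
$Q(z)^2=0$. So $I+Q(z)$ is invertible for every $z\in\C$, and
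\begin{equation}\label{fac}
    (I-zL_S)(I+Q(z))=I-zL-K(z).
\end{equation}
The map $T^{N+j}$ sends $\gamma_a(\La^{-j}t)$ to $\kappa(t)$. Hence $K_jf$ is supported in $\Int W$, and
for $t\in J$
\begin{equation}\label{K}
    (K_jf)(\kappa(t))\,\kappa'(t)
    =\sum_{a=1}^m\Big(f^a(u_{j,a}(t))\,u_{j,a}'(t)-\La^{-j}f^a(\La^{-j}t)\Big).
\end{equation}

\smallskip
\textit{Step 4. The pencil on $\cY$.}
For $f=f_i$, the right-hand side of (\ref{K}) is the derivative of
$\Phi_i(u_j(t))-\Phi_i(\La^{-j}t\mathbf 1)$. By (\ref{u}), this difference is $G_{j,i}(t)$. Thus
$K_jf_i=RB_jf_i$. If $n$ is large, then all $I_j$ lie in $\Omega$, and so $K_j=0$ on $Y'$. We obtain the
exact identity
$$
    K(z)|_{\cY}=RB(z)\Pi.
$$
In particular, $\cY$ is invariant under $K(z)$. In the decomposition $X^s=\cY\oplus Z$ we therefore have
\begin{equation}\label{tri}
    I-zL-K(z)=\begin{pmatrix}F_{11}(z)&F_{12}(z)\\0&F_{22}(z)\end{pmatrix}
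    =\begin{pmatrix}I&F_{12}(z)\\0&F_{22}(z)\end{pmatrix}
     \begin{pmatrix}F_{11}(z)&0\\0&I\end{pmatrix}.
\end{equation}

We compute $\det F_{11}$. The operator induced by $L$ on $\cY/Y$ is nilpotent, so
$\det(I-zL|_\cY)=\det(I-zA)$. On $Y$ we have $\Pi L^iR=0$ for $i<M$ and $\Pi L^iR=A^{i-M}$ for $i\ge M$.
Hence $\Pi(I-zL)^{-1}R=z^M(I-zA)^{-1}$ on $Y$ for small $z$. Using the identity
$\det(I-C_1C_2)=\det(I-C_2C_1)$, we get
\begin{equation}\label{det}
    \det F_{11}(z)=\det(I-zA)\,\det\big(I-z^M(I-zA)^{-1}B(z)\big)=\det P(z).
\end{equation}
The two ends of (\ref{det}) are polynomials, so they agree for all $z$.

\smallskip
\textit{Step 5. The pencil on $Z$.}
We claim that
\begin{equation}\label{gain}
    \|K_jf\|_{C^s}\le C(\rho/\La)^j\|f\|_{C^s},\qquad f\in Z.
\end{equation}
Let $f\in Z$ and $\|f\|_{C^s}\le1$. We estimate one term of (\ref{K}). Put $g=f^a$, $u=u_{j,a}$,
$\mu=\La^{-j}$ and $v(t)=\mu t$. Then $\|g\|_{C^s}\le C$, and $g(0)=0$ by (\ref{dec}). By (\ref{eta}) and
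$\rho^j\le\mu$, we have on $J$
$$
    \|u\|_{C^{s+1}}+\|v\|_{C^{s+1}}\le C\mu,\qquad \|u-v\|_{C^{s+1}}\le C\rho^j.
$$
For $0\le l\le s$ the chain rule gives
$$
    \big((g\circ u)u'\big)^{(l)}=\sum_{i=0}^l(g^{(i)}\circ u)\,H_{l,i}[u],
$$
where $H_{l,i}[u]$ is a universal homogeneous polynomial of degree $i+1$ in $u',\dots,u^{(l+1)}$. The same
formula holds for $v$, and
$$
    |H_{l,i}[u]|+|H_{l,i}[v]|\le C\mu^{i+1},\qquad |H_{l,i}[u]-H_{l,i}[v]|\le C\rho^j\mu^i.
$$
For $i=s$, each of the two terms is bounded by $C\mu^{s+1}$, which is at most $C\rho^j\mu$ by (\ref{s}). For
$i<s$, their difference is at most
$$
    |g^{(i)}\circ u-g^{(i)}\circ v|\,|H_{l,i}[u]|+|g^{(i)}\circ v|\,|H_{l,i}[u]-H_{l,i}[v]|
    \le C\rho^j\mu+C|g^{(i)}\circ v|\,\rho^j\mu^i.
$$
The last term is at most $C\rho^j\mu$ if $i\ge1$. The same is true if $i=0$, since $g(0)=0$ implies
$|g\circ v|\le C\mu$. This proves (\ref{gain}).

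Let $L_{22}$ be the lower right block of $L$. It is similar to the operator induced by $L$ on $X^s/\cY$. By
Lemma \ref{l1} and (\ref{s}), $X^s$ is the direct sum of the root spaces with $|\la|\ge r$ and of a closed
invariant subspace on which $L$ has spectral radius less than $r$. The root spaces lie in $\cY$. Hence the
spectral radius of $L_{22}$ is less than $r$, and $(I-zL_{22})^{-1}$ is bounded on $\{|z|\le1/r\}$. In this
disc, (\ref{gain}) gives
$$
    \|F_{22}(z)-(I-zL_{22})\|\le Cr^{-N}\sum_{j\ge n}\Big(\frac{\rho}{\La r}\Big)^j.
$$
Since $\rho<\La r$, the right-hand side tends to zero as $n\to\infty$. We fix $n$ so large that all earlier
requirements hold and $F_{22}(z)$ is invertible for $|z|\le1/r$. This choice does not depend on $P$.

By (\ref{fac}) and (\ref{tri}), near the disc $\{|z|\le1/r\}$ the family $I-zL_S$ differs from
$F_{11}(z)\oplus I$ by holomorphic invertible factors. By (\ref{det}), for $0<|z_0|\le1/r$ the algebraic
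multiplicity of $1/z_0$ for $L_S$ on $X^s$ equals the order of the zero of $\det P$ at $z_0$. Since
$S'>1/\theta$, Lemma \ref{l1} and (\ref{s}) show that these eigenvalues are the resonances of $S$. This
proves ii).
\end{proof}

Next, we choose $P$ so as to replace the resonances in one annulus.

\begin{lemma}\label{l6}
Let $T,p,\La,k,\rho,r$ be as in Proposition \ref{p1}. Let $\sigma\in\cR$ satisfy
$\sigma_{\ge\rho}=(\Res T)_{\ge\rho}$. Then for every $\ve>0$ there is $S\in\cE_d$ such that
$$
    (\Res S)_{\ge r}=\sigma_{\ge r},\qquad \|S-T\|_{C^k}<\ve,\qquad S=T\ \text{ near }p.
$$
\end{lemma}

\begin{proof}
Let $Y_0$ be the space of real functions in the sum of the root spaces of $L$ with $|\la|\ge\rho$. Let $Y_1$
be the same space for $r\le|\la|<\rho$. Put $A_i=L|_{Y_i}$.

There is a real function $e\in X^\infty\setminus\{0\}$ with $Le=0$. Indeed, take a real smooth $f\ne0$
supported in a small arc. Let $e=(f\circ T)T'$ on one component of the preimage of this arc, let
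$e=-(f\circ T)T'$ on another one, and let $e=0$ elsewhere. We apply Proposition \ref{p1} to
$$
    Y=Y_0\oplus Y_1\oplus\R e,\qquad A=A_0\oplus A_1\oplus0,
$$
and obtain $\delta$ and $n_0$.

Let $\tau$ be the part of $\sigma$ in $\{r\le|\la|<\rho\}$. Choose $t<1$ such that all points of $\tau$ and
all eigenvalues of $A_1$ have modulus less than $t\rho$. Then $\|A_1^j\|\le C(t\rho)^j$. Let $a,b$ be given by
Lemma \ref{l4} for $t,r,n_0$ and a number $\delta'>0$. We put
$$
    P(z)=(I-zA_0)\oplus a(zA_1)\oplus\beta(z),\qquad
    \beta(z)=\prod_{\la\in\tau}(1-\la z)\,b(\la z).
$$
The polynomial $\beta$ is real, since $\tau$ is invariant under conjugation. The polynomial $P(z)-(I-zA)$ is
divisible by $z^{n_0}$. The $j$-th coefficient of $a(zA_1)-(I-zA_1)$ has norm at most $C\delta'\rho^j$, and
$$
    |\beta-1|_{1/\rho}\le(1+\delta')^{\#\tau}-1.
$$
So $P$ satisfies (\ref{P}) if $\delta'$ is small.

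In the disc $\{|z|\le1/r\}$ the functions $\det a(zA_1)$ and $b(\la z)$, $\la\in\tau$, have no zeros. Hence
the zeros of $\det P$ in this disc are those of $\det(I-zA_0)\prod_{\la\in\tau}(1-\la z)$. Their reciprocals
form the multiset $\sigma_{\ge r}$. Proposition \ref{p1} now gives the required map.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t2}]
We may assume that $\ve<\min T'-1$. For $\nu\ge0$ we put
$$
    \rho_\nu=\rho\La^{-\nu/2},\qquad k_\nu=k+\lfloor\nu/2\rfloor.
$$
Then $\rho_\nu\le\La^{-k_\nu}$ and $\rho_\nu/\La<\rho_{\nu+1}<\rho_\nu$. We start with $T_0=T$ and apply
Lemma \ref{l6} successively, with $(k_\nu,\rho_\nu,\rho_{\nu+1})$ in place of $(k,\rho,r)$. This is possible
because each new map coincides with the previous one near $p$, so that $\La$ does not change. We obtain maps
$T_\nu\in\cE_d$ such that
$$
    (\Res T_\nu)_{\ge\rho_\nu}=\sigma_{\ge\rho_\nu},\qquad
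    \|T_{\nu+1}-T_\nu\|_{C^{k_\nu}}<2^{-\nu-1}\ve.
$$
Since $k_\nu\to\infty$, the maps $T_\nu$ converge with all derivatives to a smooth map $S$ of degree $d$. It
satisfies $\|S-T\|_{C^k}<\ve$, $S(p)=p$ and $S'(p)=\La$. In particular, $S\in\cE_d$.

Let $r>0$ be different from the moduli of all resonances of $S$. For large $\nu$ we have
$(\Res T_\nu)_{\ge r}=\sigma_{\ge r}$. Lemma \ref{l2} then gives $(\Res S)_{\ge r}=\sigma_{\ge r}$. Such $r$
can be taken arbitrarily small, and hence $\Res S=\sigma$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t1}]
i) By Lemma \ref{l1}, the mapping takes values in $\cR$. Let $\sigma\in\cR$. There is $\La_0\in(1,d)$ such that
$|\la|<1/\La_0$ for all $\la\in\sigma$. Take any $\La\in(1,\La_0)$, and let $T$ be the map from Lemma \ref{l3}.
For $\rho=1/\La$, both $\sigma_{\ge\rho}$ and $(\Res T)_{\ge\rho}$ are empty. Theorem \ref{t2} with $k=1$ gives
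$S_\La\in\cE_d$ such that
\begin{equation}\label{SL}
    \Res S_\La=\sigma,\qquad S_\La(0)=0,\qquad S_\La'(0)=\La.
\end{equation}

ii) Let $\omega$ be the invariant probability density of $S_\La$, and let $\psi(x)=\int_0^x\omega\,dy$. By Lemma
\ref{l1}, $\psi$ is a smooth diffeomorphism of $\T$. The map $\widetilde S_\La=\psi\circ S_\La\circ\psi^{-1}$
preserves the Lebesgue measure. So the $d$ positive numbers $1/\widetilde S_\La'(y)$, where $y$ runs over the
preimages of any point, add up to $1$. This shows that $\widetilde S_\La\in\cE_d$.

The automorphism $f\mapsto(f\circ\psi)\psi'$ of $X^\infty$ intertwines the two transfer operators. Hence
$\Res\widetilde S_\La=\sigma$. The multipliers at the $d-1$ fixed points are invariants of $C^1$ conjugacy, and
one of them equals $\La$. Therefore a conjugacy class contains at most $d-1$ of the maps $\widetilde S_\La$,
$1<\La<\La_0$, and these maps represent a continuum of classes.
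\end{proof}

\section{Counting function and trace formula}

\begin{proof}[\bf Proof of Corollary \ref{c1}]
i) Let $T\in\cE_d$, $k\ge1$ and $\ve>0$. We apply Theorem \ref{t2} at any fixed point, with $\rho=\La^{-k}$ and
$\sigma=(\Res T)_{\ge\rho}$. The resulting map is $\ve$-close to $T$ in $C^k$ and has finitely many resonances.

ii) For $m\ge1$, let $\mathcal U_m$ be the set of maps that have more than $mg(r)$ resonances in $\{|\la|>r\}$
for some $r<1/m$. Let $\mathcal V_m$ be the set of maps with $\cN(r,T)<h(r)/m$ for some $r<1/m$. By Lemma
\ref{l2}, the number of resonances in $\{|\la|>r\}$ is lower semicontinuous in $T$, and $\cN(r,T)$ is upper
semicontinuous. So both sets are open.

The set $\mathcal V_m$ is dense by i), since $h(r)\to\infty$. To see that $\mathcal U_m$ is dense, we repeat the
proof of i) with one change. We fix $r<\min(\rho,1/m)$ and add to $\sigma$ a point of the interval $(r,\rho)$
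with multiplicity greater than $mg(r)$.

Since $\cE_d$ is a Baire space, $\bigcap_m(\mathcal U_m\cap\mathcal V_m)$ is a dense $G_\delta$ set. Its elements
satisfy both relations.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{c2}]
i) Apply Theorem \ref{t1} to $\sigma=\{1/\log(j+2)\mid j\ge1\}$.

ii) Take the map $S_\La$ from (\ref{SL}) with $\sigma=\emptyset$ and $\La^{n_0}<2$. The right-hand side of
(\ref{tr}) equals $1$. All terms on the left-hand side are positive, and for $n\le n_0$ the term with $x=0$ equals
$1/(\La^n-1)>1$.
\end{proof}

\begin{thebibliography}{BKL22}

\bibitem[A17]{A17} A. Adam, Generic non-trivial resonances for Anosov diffeomorphisms.
Nonlinearity 30 (2017), 1146--1164.

\bibitem[B00]{B00} V. Baladi, Positive transfer operators and decay of correlations.
World Scientific, 2000.

\bibitem[BJS17]{BJS17} O. F. Bandtlow, W. Just, J. Slipantschuk, Spectral structure of transfer
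operators for expanding circle maps. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017), 31--43.

\bibitem[BN19]{BN19} O. F. Bandtlow, F. Naud, Lower bounds for the Ruelle spectrum of analytic
expanding circle maps. Ergodic Theory Dynam. Systems 39 (2019), 289--310.

\bibitem[BKL22]{BKL22} O. Butterley, N. Kiamari, C. Liverani, Locating Ruelle--Pollicott resonances.
Nonlinearity 35 (2022), 513--566.

\bibitem[C87]{C87} Y. Colin de Verdi\`ere, Construction de laplaciens dont une partie finie du spectre
est donn\'ee. Ann. Sci. \'Ecole Norm. Sup. 20 (1987), 599--615.

\bibitem[GS71]{GS71} I. C. Gohberg, E. I. Sigal, An operator generalization of the logarithmic residue
theorem and the theorem of Rouch\'e. Math. USSR-Sb. 13 (1971), 603--625.

\bibitem[H93]{H93} H. Hennion, Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens.
Proc. Amer. Math. Soc. 118 (1993), 627--634.

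\bibitem[J20]{J20} M. J\'ez\'equel, Local and global trace formulae for smooth hyperbolic
diffeomorphisms. J. Spectr. Theory 10 (2020), 185--249.

\bibitem[J21]{J21} M. J\'ez\'equel, Transfer operators for ultradifferentiable expanding maps of the
circle. Ergodic Theory Dynam. Systems 41 (2021), 2049--2068.

\bibitem[KL99]{KL99} G. Keller, C. Liverani, Stability of the spectrum for transfer operators.
Ann. Scuola Norm. Sup. Pisa Cl. Sci. 28 (1999), 141--152.

\bibitem[KR04]{KR04} G. Keller, H. H. Rugh, Eigenfunctions for smooth expanding circle maps.
Nonlinearity 17 (2004), 1723--1730.

\bibitem[K04]{K04} E. Korotyaev, Inverse resonance scattering on the half line.
Asymptot. Anal. 37 (2004), 215--226.

\bibitem[N12]{N12} F. Naud, The Ruelle spectrum of generic transfer operators.
Discrete Contin. Dyn. Syst. 32 (2012), 2521--2531.

\bibitem[PS23]{PS23} M. Pollicott, B. Sewell, Explicit examples of resonances for Anosov maps of the
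torus. Nonlinearity 36 (2023), 110--132.

\bibitem[R76]{R76} D. Ruelle, Zeta-functions for expanding maps and Anosov flows.
Invent. Math. 34 (1976), 231--242.

\bibitem[R89]{R89} D. Ruelle, The thermodynamic formalism for expanding maps.
Comm. Math. Phys. 125 (1989), 239--262.

\bibitem[S02]{S02} O. Sarig, Subexponential decay of correlations. Invent. Math. 150 (2002), 629--653.

\bibitem[SBJ13]{SBJ13} J. Slipantschuk, O. F. Bandtlow, W. Just, Analytic expanding circle maps with
explicit spectra. Nonlinearity 26 (2013), 3231--3245.

\bibitem[S57]{S57} S. Sternberg, Local $C^n$ transformations of the real line.
Duke Math. J. 24 (1957), 97--102.

\bibitem[W67]{W67} W. M. Wonham, On pole assignment in multi-input controllable linear systems.
IEEE Trans. Automat. Control 12 (1967), 660--665.

\end{thebibliography}

\end{document}
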